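# Local volumes and products of thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local volume of a Gorenstein canonical singularity of dimension $n$ is, up to a factor depending only on $n$, the product of the log canonical thresholds of $n$ independent functions. The same thresholds control the whole Hilbert function of the singularity.

## §1 Introduction

Our main result is

**1.1 Theorem.** *For every $n$ there is a constant $C$ with the following property. Let $x\in X$ be a Gorenstein canonical singularity of dimension $n$. Let $v$ be the valuation which minimises the normalised volume, scaled to have log discrepancy one.*

*Then there are functions $f_1,\dots,f_n\in\mathfrak m_x$, with algebraically independent initial forms in $\operatorname{gr}_v\mathcal O_{X,x}$, whose log canonical thresholds $c_1,\dots,c_n$ at $x$ satisfy*
$$c_1c_2\cdots c_n\ \le\ \widehat{\operatorname{vol}}(x,X)\ \le\ C\,c_1c_2\cdots c_n .$$
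*Moreover, for every $s\ge0$,*
$$C^{-1}\prod_i(1+c_is)\ \le\ \dim \mathcal O_{X,x}/\{f\mid v(f)>s\}\ \le\ C\prod_i(1+c_is).$$

Here $\widehat{\operatorname{vol}}(x,X)$ is the local volume of Li [L], the minimum of $A_X(w)^n\operatorname{vol}(w)$ over the valuations $w$ centred at $x$. For example, the surface $xy=z^k$ has local volume $4/k$, and the functions $z$ and $x$ have thresholds $1$ and $1/k$.

One may think of (1.1) as Minkowski's second theorem for singularities, the numbers $1/c_i$ being the successive minima. As in the geometry of numbers, one inequality is easy. The point of the other is that $C$ does not depend on the singularity, although these singularities are far from forming a bounded family.

The Gorenstein hypothesis is necessary. The quotient singularity $\frac1r(1,1)$ has local volume $4/r$, while every function vanishing at the origin has threshold at most $2/r$. Passing to the index one cover gives the correct statement in general.

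**1.2 Corollary.** *Let $x\in X$ be a klt singularity of dimension $n$ and Gorenstein index $r$. There are effective Weil divisors $D_1,\dots,D_n$, each linearly equivalent near $x$ to a multiple of $K_X$, whose equations on the index one cover have algebraically independent initial forms, such that*
$$\prod_i\operatorname{lct}_x(D_i)\ \le\ r\cdot\widehat{\operatorname{vol}}(x,X)\ \le\ C\prod_i\operatorname{lct}_x(D_i).$$

There is also a global version.

**1.3 Theorem.** *Fix $n$ and $\alpha>0$. There are integers $N$ and $C$ with the following property. Let $X$ be a klt Fano variety of dimension $n$ whose global log canonical threshold is at least $\alpha$. Let $r_i$ be the least $r$ such that the image of $|-rK_X|$ has dimension at least $i$. Then*
$$C^{-1}\prod_i\Big(1+\frac r{r_i}\Big)\ \le\ h^0(X,-rK_X)\ \le\ C\prod_i\Big(1+\frac r{r_i}\Big)$$
*for every positive multiple $r$ of $N$. In particular $(-K_X)^n\,r_1\cdots r_n$ lies between two positive constants.*

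This applies to all K-semistable Fano varieties, with $\alpha=1/(n+1)$, see [BJ]. No bound on the volume or on the singularities is assumed.

McKernan and Prokhorov [MP] showed that the minimal model program and the Alexeev–Borisov conjecture force unbounded sequences of thresholds to accumulate in lower dimension. Their conclusions were proved in every dimension by Hacon, McKernan and Xu [HMX], and the conjecture was proved by Birkar [B2].

Boundedness is by now also understood in terms of volume. Jiang [J] proved that the varieties in (1.3) are bounded once their volume is bounded below. Xu and Zhuang [XZ3] proved the local analogue for K-semistable cones; see also [HLQ]. These results give no uniform description as the volume tends to zero. In that range one has upper bounds for the volume, such as the bound by the minimal log discrepancy in [H].

Theorem 1.1 describes the unbounded case, and again the dimension drops. Along a sequence whose volumes tend to zero, we may assume that exactly $e$ of the thresholds stay away from zero, where $1\le e<n$. The Hilbert functions then grow like $s^e$ over longer and longer ranges. The proof shows that each large gap between the successive minima comes from a fibration with log Calabi–Yau fibres, see (3.2).

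The first of the functions $f_i$ is supplied by Birkar's theorem on complements [B1]. The comparison between thresholds and the valuation $v$ is due to Zhuang [Z]. Ambro and Ito [AI] prove a Minkowski theorem for arbitrary line bundles, with successive minima defined by Seshadri-type constants at a general point. What is new here is that the minima are realised by functions.

We do not prove the ACC for minimal log discrepancies or the termination of flips. Our constants are not explicit.

## §2 Sketch of proof of (1.1)

We degenerate $X$ to its K-semistable cone, compactify the cone, and choose a bounded complement. This gives a projective log Calabi–Yau pair and an ample divisor $L$ supported on the boundary. The problem is to count the rational functions with poles bounded by $sL$.

Fix a scale $m$. Call a boundary divisor, or a log canonical place, *light* if its coefficient in $mL$ is small. The functions with no poles along light divisors generate a field $K_m$. These fields increase with $m$, so they jump at most $n$ times. We show that the jumps occur at the successive minima.

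For the upper bound we use the ACC for thresholds. On the fibres over $K_m$, subtracting $mL$ hardly changes the boundary. The ACC then forces any threshold of a member of $|mL|_{\mathbb Q}$ to be computed by a valuation which is already a log canonical place relative to the base. Iterating this bounds the weighted order of vanishing of a section at a general point.

For the lower bound we have to construct functions. We show that the varieties which appear between two consecutive fields are bounded. This fails if some very light divisor does not dominate the base, and §6 rules that out using K-semistability. We then find functions on these bounded varieties and extend them.

## §3 Precise definitions and statement of results

We work over $\mathbb C$. For a $\mathbb Q$-divisor $L$ and a real number $s\geq 0$, let $H^0(sL)$ be the space of rational functions $g$ with $\operatorname{div}g+sL\ge0$.

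**3.1 Definition.** Fix a positive integer $N$ and a rational number $c\ge1$. An **$(N,c)$-triple** $(X,B,L)$ consists of a projective log canonical pair $(X,B)$ and an ample $\mathbb Q$-divisor $L$, subject to the conditions below. For a prime divisor $E$ over $X$, write $a(E)$ for the log discrepancy with respect to $(X,B)$ and put $\ell(E)=\operatorname{ord}_EL$.

1. $N(K_X+B)\sim0$.
2. $L-B$ is effective and supported on $\lfloor B\rfloor$.
3. $\operatorname{ord}_E\Gamma\le c\,(a(E)+\ell(E))$ for every $E$ and every effective $\Gamma\sim_{\mathbb Q}L$.

The **successive minimum** $d_i$ is the least $s$ such that $H^0(sL)$ contains $i$ algebraically independent functions.

We write $P\asymp Q$ if $P/Q$ lies between two positive constants which depend only on the fixed parameters.

**3.2 Theorem.** *Fix $n$, $N$ and $c$. For every $(N,c)$-triple of dimension $n$ we have $d_1\ge1/c$ and*
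$$h^0(sL)\asymp\prod_{i=1}^n(1+s/d_i)\qquad\text{for all }s\ge0 .$$
*Further, there is a constant $C$ such that, if $d_{i+1}>Cd_i$, then the Stein factorisation of the map defined by $H^0(d_iL)$ is birational to a contraction of Fano type onto a variety of dimension $i$, on which the crepant transform of $B$ is effective.*

**3.3 Theorem.** *Fix $n$ and $0<\alpha\le 1$. Let $R=\bigoplus_{k\ge0}R_k$ be a finitely generated graded ring of dimension $n$ with $R_0=\mathbb C$, such that $Y=\operatorname{Spec}R$ is Gorenstein and klt. Rescale the degree so that a homogeneous generator of $\omega_Y$ has degree one. Suppose that $\operatorname{lct}(Y,f)\ge\alpha/\deg f$ for every nonzero homogeneous $f$ of positive degree.*

*Let $d_i(R)$ be the least $s$ such that $R_{\le s}$ contains $i$ algebraically independent elements. Then $d_1(R)\asymp1$ and*
$$\dim R_{\le s}\asymp\prod_{i=1}^n\big(1+s/d_i(R)\big)\qquad\text{for all }s\ge0.$$

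We use [BCHM] freely. In particular, on a $\mathbb Q$-factorial variety of Fano type over a base we may run the MMP for any divisor, and nef divisors are semiample. The image of a variety of Fano type under a contraction is of Fano type [PSh]. We also need the following results.

**3.4** ([HMX]). In fixed dimension, log canonical thresholds with coefficients in DCC sets satisfy the ACC. If projective log canonical pairs with $K+\Delta\equiv0$ have coefficients in a DCC set, then they have coefficients in a finite set.

**3.5** ([B1]). For each dimension there is an $N$ such that every klt log Fano pair $(U,\Delta)$ with standard coefficients has a log canonical boundary $B\ge\Delta$ with $N(K_U+B)\sim0$.

**3.6** ([B2], [B3]). Fix the dimension and $\epsilon>0$.

1. The projective varieties $W$ with an $\epsilon$-lc pair $(W,\Delta)$, where $\Delta$ is big and $K_W+\Delta\sim_{\mathbb Q}0$, are bounded. So are $\epsilon$-lc Fano varieties.
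2. Suppose that $(W,\Delta)$ is projective and $\epsilon$-lc, that $A$ is very ample of bounded degree, that $D\ge0$ is $\mathbb Q$-Cartier, and that $A-\Delta$ and $A-D$ are pseudo-effective. Then $\operatorname{lct}(W,\Delta;D)$ is bounded away from zero.
3. If $W$ is projective and $\epsilon$-lc, $D$ is a nef and big integral divisor, and $D-K_W$ is pseudo-effective, then a bounded multiple of $D$ defines a birational map.

**3.7** ([B4, Theorem 1.1]). Given $n$ and $\epsilon$ there is $\delta>0$ with the following property. If $g\colon V\to Y$ is a Mori fibre space, with $V$ $\mathbb Q$-factorial, $\epsilon$-lc and of dimension at most $n$, then $Y$ is $\delta$-lc, and the multiplicities of the fibres over the codimension one points of $Y$ are at most $1/\delta$.

**3.8** ([PS, Theorem 1.7]). Let $(V,\Delta)$ be a projective log smooth log canonical pair, let $P\sim_{\mathbb Q}k(K_V+\Delta)$ be an integral divisor, where $k$ is a positive integer, and let $y\colon V\to\mathbb P^e$ be a morphism. Then $y_*\mathcal O_V(P)\otimes\mathcal O(k(e+1))$ is globally generated.

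The canonical bundle formula is recalled in (4.5) and the properties of the minimising valuation in (9.1).

## §4 Light divisors

In §§4–8 we fix an $(N,c)$-triple $(X,B,L)$ of dimension $n$. Constants depend only on $n$, $N$ and $c$.

The following consequence of (3.4) is standard in the theory of complements; compare [B1].

**4.1 Lemma.** *There is a rational constant $0<\theta_0\le\frac12$ with the following property. Let $V$ be $\mathbb Q$-factorial of dimension $n$ and of Fano type over $T$. Let $S$ be a boundary with $NS$ integral. Suppose that there is a log canonical boundary $\Delta\ge(1-\theta_0)S$ with $K_V+\Delta\sim_{\mathbb Q,T}0$.*

*Then there is a log canonical boundary $\Delta^+\ge S$ with $K_V+\Delta^+\sim_{\mathbb Q,T}0$.*

*Proof.* Run a $-(K_V+S)$-MMP over $T$, and let $V'$ be the result. The pair $(V',\Delta')$ is log canonical, and hence so is $(V',(1-\theta_0)S')$. By (3.4), $(V',S')$ is log canonical if $\theta_0$ is small.

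If the MMP ends with a Mori fibre space, then $K+tS'$ is numerically trivial on the general fibre for some $t\in[1-\theta_0,1)$, and $S'$ meets that fibre. For small $\theta_0$ this contradicts (3.4). So $-(K_{V'}+S')$ is semiample over $T$. Add a general member to $S'$ and take the crepant transform on $V$. This transform is at least $S$, by the negativity lemma. ∎

Put $\eta=\theta_0/N$. Note that $a(E)\in\frac1N\mathbb Z$, so $a(E)\le\eta$ implies $a(E)=0$.

By (3.1.3) we have $a+m\ell>0$ for every $m>0$. Thus the sub-pair $(X,B-mL)$ is sub-klt, and only finitely many divisors have $a+m\ell<1$.

We always denote by $G$ a divisor of the form $\frac1kG'$, where $G'\in|kL|$ is general and $k$ is sufficiently large and divisible. By Bertini's theorem $\operatorname{ord}_EG'\le a(E)+m\ell(E)$, so
$$m\operatorname{ord}_EG\le\tfrac12\big(a(E)+m\ell(E)\big)\qquad\text{for every }E.\tag{4.1.1}$$

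**4.2 Definition.** Let $m>0$ be rational. A divisor $E$ over $X$ is **$m$-light** if $m\ell(E)\le\eta$, and either $E$ is a divisor on $X$ or $a(E)=0$. Let $\mathcal O_m$ be the ring of rational functions with no pole along any $m$-light divisor, and let $K_m$ be its field of fractions.

A subfield $K\subset\mathbb C(X)$ is **$m$-good** if it is the function field of the base of a contraction $X'\to Z$ of quasi-projective varieties, where $X'$ is $\mathbb Q$-factorial and birational to $X$, and every prime divisor on $X'$ is $m$-light.

Divisors on $X$ outside the support of $B$ are always light. A light divisor with $\ell>0$ has $1-a\ge1/N$. Hence every $m$-light divisor satisfies
$$1-a(E)-m\ell(E)\ \ge\ (1-\theta_0)(1-a(E))\ \ge\ 0.\tag{4.2.1}$$
An $m$-good field is $s$-good for every $s\le m$. It contains $\mathcal O_m$, since an element of $\mathcal O_m$ has no poles on the generic fibre.

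**4.3 Lemma.** *The field $K_m$ is $m$-good. More precisely, there is a contraction of Fano type $X'\to\operatorname{Spec}\mathcal O_m$, with $X'$ $\mathbb Q$-factorial, such that the prime divisors on $X'$ are exactly the $m$-light divisors.*

*Proof.* For small $s>0$ the pair $(X,B-sL+sG)$ is klt, its boundary is effective and big, and its log canonical class is trivial. Use it to extract the exceptional $m$-light divisors. The resulting $\mathbb Q$-factorial variety is of Fano type.

Let $D$ be the sum of its prime divisors which are not $m$-light, and run a $D$-MMP. Only components of $D$ are contracted. At the end $D$ is the pullback of an effective ample $\mathbb Q$-divisor under a contraction, whose base is a point if $D$ has disappeared. Remove the support of this divisor from the base. ∎

The fields $K_m$ increase with $m$. For small $m$ every divisor on $X$ is light, so $K_m=\mathbb C$. For large $m$, the ring $\mathcal O_m$ is the coordinate ring of the affine variety $X\setminus\operatorname{Supp}L$. The set of light divisors does not change when $m$ is slightly decreased. This justifies the following notation.

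**4.4 Notation.** There are rational numbers $0<m_0<\dots<m_{k-1}$ and fields
$$\mathbb C=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_k=\mathbb C(X)$$
such that $K_m=F_j$ for $m_{j-1}<m\le m_j$. Here $m_{-1}=0$ and $m_k=\infty$. Let $n_j$ be the transcendence degree of $F_j$. Each $F_j$ is algebraically closed in $\mathbb C(X)$, so $k\le n$.

**4.5 The canonical bundle formula.** Let $K=\mathbb C(Z)$ be $m$-good, and let $E$ be a divisor over $X$. If $\operatorname{ord}_E$ is trivial on $K$, we call $E$ **horizontal** and put $\mu(E)=0$. Otherwise its restriction is $\mu(E)\operatorname{ord}_b$ for a prime divisor $b$ over $Z$ and a positive integer $\mu(E)$. We then say that $E$ is **vertical** and **lies over** $b$. For $0\le s\le m$ put
$$\delta_s(b)=\min_{E\text{ over }b}\frac{a(E)+s\ell(E)}{\mu(E)}.$$
The minimum is attained on a log resolution.

For rational $0<s\le m$, the function $a+s\ell$ is the log discrepancy of the generalised sub-pair with boundary $B-sL$ and nef part $sL$. Its generalised log canonical class is trivial. By (4.2.1) its boundary is effective on the generic fibre of $X'\to Z$. So the generalised canonical bundle formula [F, Theorem 1.4] applies. It says that on every sufficiently high smooth projective model $\tilde Z$ of $K$,
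$$K_{\tilde Z}+\sum_b(1-\delta_s(b))\,b+M\sim_{\mathbb Q}0$$
with $M$ nef, and that $\delta_s$ is the log discrepancy function of the sub-pair $(\tilde Z,\sum(1-\delta_s(b))b)$.

## §5 Over a divisor of the base

In this section $K$ is an $m$-good field, $X'\to Z$ is as in (4.2), and $b$ is a divisor over $Z$. Call a divisor over $X$ **relevant** if it is horizontal or lies over $b$. Given an effective $\Gamma\sim_{\mathbb Q}mL$ and $\kappa\in\mathbb Q$, put
$$\varphi(E)=a(E)+m\ell(E)-\operatorname{ord}_E\Gamma-\kappa\,\mu(E)$$
for relevant $E$. Over the generic point of $b$, this is the log discrepancy of a sub-pair whose log canonical class is trivial over the base. By (4.2.1), its coefficients $1-\varphi$ are nonnegative on the horizontal divisors of $X'$.

**5.1 Lemma.** *Suppose that $\varphi>0$. Let $\mathcal E$ be a finite set of relevant divisors with $\varphi<1$, at most one of which is vertical.*

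*Then there is a contraction of Fano type $f\colon V\to T$, birational to $X'\to Z$, with $V$ $\mathbb Q$-factorial and $T$ smooth, whose horizontal divisors are those of $X'$ together with those of $\mathcal E$. If $\mathcal E$ contains a vertical divisor $E$, then $b$ is a divisor on $T$ and $f^*b=\mu(E)E$. Otherwise $b$ has no centre on $T$.*

*Proof.* Take a smooth model $T$ of $K$ on which $b$ is a divisor, and a log resolution $W\to T$ of all the data, on which the members of $\mathcal E$ appear. Shrink $T$ about the generic point of $b$, so that all the exceptional divisors and boundary components on $W$ are relevant. Remove $b$ if $\mathcal E$ has no vertical member.

Let $\Delta=\sum(1-\varphi(P))P$, so that $K_W+\Delta\sim_{\mathbb Q,T}0$. Let $Q$ be the sum of the relevant divisors on $W$ which are neither in $\mathcal E$ nor horizontal divisors of $X'$. Raise the coefficients of $\Delta$ along $Q$ to a number just below one. This gives a klt boundary $\Theta$, and $K_W+\Theta$ is $\mathbb Q$-linearly equivalent over $T$ to an effective divisor with support $Q$. The support of $\Theta$ contains the horizontal part of the pullback of $\Gamma$, so $\Theta$ is big over $T$.

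Let $V$ be a good minimal model of $(W,\Theta)$ over $T$. Only components of $Q$ are contracted, and the remaining ones support a divisor which is semiample over $T$. None of them is horizontal, because the horizontal part of $Q$ is exceptional over the generic fibre of $X'$. A nef effective divisor supported over $b$ which misses $E$ is zero. So $Q$ is contracted. The transform of $\Theta$ is then a big klt boundary with trivial log canonical class over $T$, so $V$ is of Fano type over $T$. ∎

The next lemma is the source of our upper bounds.

**5.2 Lemma.** *Suppose that $\varphi\ge0$, and that $\varphi(E)=0$ for some relevant $E$. Then $a(E)=\delta_0(b)\mu(E)$.*

*Proof.* Apply (5.1) to $\mathcal E=\{E\}$ and to the function $(1-t)\varphi+t(a+m\ell-m\operatorname{ord}G)$, for small $t>0$. After shrinking $T$, the function $\varphi$ itself defines a log canonical boundary $\Delta$ on $V$ with $K_V+\Delta\sim_{\mathbb Q,T}0$.

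Let $B_V$ be the crepant transform of $B$. Let $S$ be the horizontal part of $B_V$, with the coefficient of $E$ set equal to one. By (4.2.1), $\Delta\ge(1-\theta_0)S$. So (4.1) gives a log canonical boundary $\Delta^+\ge S$ with $K_V+\Delta^+\sim_{\mathbb Q,T}0$.

The difference $\Delta^+-B_V$ is trivial over $T$ and its horizontal part is effective. Hence its horizontal part is zero. If $E$ is horizontal, this says that $a(E)=0$.

Otherwise $\Delta^+=B_V+\kappa'f^*b$ over the generic point of $b$, for some $\kappa'$. As $\Delta^+$ is log canonical and has coefficient one along $E$, we get $a\ge\kappa'\mu$ over $b$, with equality at $E$. Thus $\kappa'=\delta_0(b)$. ∎

We also need a version of (3.7) which assumes nothing about horizontal divisors.

**5.3 Lemma.** *For every rational $0<\epsilon\le1$ there is a rational constant $0<\gamma(\epsilon)\le\epsilon$ such that, if $a(E)+m\ell(E)\ge\epsilon$ for all $E$ over $b$, then $\delta_m(b)\ge\gamma(\epsilon)$.*

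*Proof.* Take $\Gamma=mG$, and write $\varphi_\kappa$ for $\varphi$. By (4.1.1), $\varphi_0>0$, and $\varphi_0\ge\epsilon/2$ over $b$. As long as $\varphi_\kappa\ge0$, its minimum over $b$ is attained on a fixed log resolution. So there is $\kappa>0$ for which this minimum equals $\epsilon/4$. Let $E$ attain it. Then
$$\delta_m(b)\ge\kappa\ge\frac{\epsilon}{4\mu(E)},$$
and it suffices to bound $\mu(E)$.

Apply (5.1) to $\varphi_\kappa$, with $\mathcal E$ consisting of $E$ and the horizontal divisors with $\varphi_\kappa<\epsilon/4$. Every relevant divisor which is exceptional over $V$ has $\varphi_\kappa\ge\epsilon/4$, and $\varphi_\kappa$ defines an effective boundary on $V$. So $V$ is $\epsilon/4$-lc, after shrinking $T$.

It remains to show that an irreducible fibre $f^*b=\mu E$ of a $\mathbb Q$-factorial $\epsilon'$-lc variety of Fano type over $T$ has multiplicity bounded in terms of $n$ and $\epsilon'$. If $f$ is birational then $\mu=1$. Otherwise run a $K_V$-MMP over $T$. It does not contract $E$, which is trivial over $T$, and it ends with a Mori fibre space $V'\to Y$. The variety $Y$ is $\mathbb Q$-factorial and of Fano type over $T$, and its fibre over $b$ is irreducible. We conclude by (3.7) and induction on the relative dimension. ∎

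## §6 Very light divisors are horizontal

The aim of this section is to prove

**6.1 Proposition.** *There is a constant $\gamma_0>0$ such that $\delta_{m_{j-1}}(b)\ge\gamma_0$ for $1\le j\le k$ and every divisor $b$ of the field $F_j$.*

Put $\epsilon=\gamma(\eta)/5$ and $\epsilon_1=\min\{\epsilon,1/(8c)\}$.

**6.2 Lemma.** *For every $\gamma>0$ there is a constant $\Lambda\ge 1$ with the following property. Suppose that $K$ is $s$-good, that $\delta_s(b)\ge\gamma$ for every divisor $b$ of $K$, and that some vertical divisor $E_0$ has $a(E_0)=0$ and $s\ell(E_0)\le\epsilon_1$.*

*Then $K_{s/\Lambda}$ is a proper subfield of $K$.*

*Proof.* By (3.6.1) there is a constant $C_0$ such that every $\min\{\epsilon,\gamma\}$-lc Fano variety of dimension at most $n$ has complete intersection curves, for some very ample divisor, of anticanonical degree at most $C_0$. Put $C_1=1+2C_0$.

If $\eta<s<NC_1/\epsilon$, replace $s$ by $\eta$. This changes $s$ and $\gamma$ by a bounded factor, and we recompute $C_0$ and $C_1$. So we may assume that either $s\le\eta$ or $s\ge NC_1/\epsilon$. Put $s'=s$ in the first case and $s'=s+N$ in the second. In both cases
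$$s'\le2s,\qquad (s'-s)\,C_1/s\le\epsilon .$$
Moreover, every divisor $P$ on $X$ which is not $s$-light satisfies
$$a(P)+s\ell(P)\le s'\ell(P).\tag{6.2.1}$$
Indeed, this is clear if $a(P)=0$. Otherwise $1/N\le\ell(P)<1$ by (3.1.2), so $s>\eta$ and $a(P)\le N\ell(P)$.

*Step 1: a divisor on the base.* Let $E_0$ lie over $b_0$. Choose $\tilde Z$ as in (4.5), high enough to contain $b_0$ and every $b$ over which there lies a divisor of $X$. Call a divisor $b$ on $\tilde Z$ **covered** if some $s$-light divisor on $X$ lies over it. Covered divisors have $\delta_s(b)\le1$, and all but finitely many divisors are covered. Put
$$\nu(b)=\begin{cases}\delta_s(b)&\text{if $b$ is covered,}\\ \min\{\epsilon,\delta_s(b)\}&\text{otherwise,}\end{cases}$$
and
$$\Theta=\sum(1-\nu(b))\,b,\qquad Q=\sum(\delta_s(b)-\nu(b))\,b .$$
We may assume that $\Theta$ has simple normal crossings. Then $(\tilde Z,\Theta)$ is $\min\{\epsilon,\gamma\}$-lc, and $K_{\tilde Z}+\Theta+M\sim_{\mathbb Q}Q\ge0$. Since $\delta_s(b_0)\le\epsilon_1$, the divisor $b_0$ does not appear in $Q$, and its coefficient in $\Theta$ is at least $3/4$.

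Let $\tau\ge0$ be the largest number such that $Q-\tau b_0$ is pseudo-effective. Fix an effective ample divisor $A$ on $\tilde Z$. For every rational $t>0$ there is $g_t\in K^*\otimes\mathbb Q$ such that
$$Q_t=\operatorname{div}g_t+Q-\tau b_0+tA\ge0 .$$
Below, $O(t)$ refers to the limit $t\to0$ with all other data fixed.

Consider $g_t$ on $X$. It has order zero along horizontal divisors, and order at least $-O(t)$ along divisors lying over a covered $b$. A divisor $P$ on $X$ lying over an uncovered $b$ is not $s$-light, so (6.2.1) gives
$$\operatorname{ord}_Pg_t\ge-\mu(P)\delta_s(b)-O(t)\ge-s'\ell(P)-O(t).$$
Hence there is a fixed effective divisor $L'$, $\mathbb Q$-linearly equivalent to a multiple of $L$, such that
$$\operatorname{div}_Xg_t+s'L+tL'\ge0.\tag{6.2.2}$$
This divisor has order at least $\tau-O(t)$ along $E_0$. By (3.1.3),
$$\tau\le c\,s'\ell(E_0)\le2c\epsilon_1\le\tfrac14 .$$

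*Step 2: a Mori fibre space.* Choose a rational number $\tau'$ with $\tau<\tau'\le\frac12$ and $4C_0(\tau'-\tau)\le\epsilon$. Then $K_{\tilde Z}+\Theta-\tau'b_0+M$ is not pseudo-effective. Add a small ample divisor to $M$, replace the sum by a general effective divisor with small coefficients, and run the MMP. We obtain a Mori fibre space $Z'\to Z_1$ whose general fibre is a $\min\{\epsilon,\gamma\}$-lc Fano variety.

Let $\Sigma$ be a general complete intersection curve in this fibre, with $-K\cdot\Sigma\le C_0$. It lies in the open set where $Z'$ is isomorphic to $\tilde Z$, so we regard it as a member of a covering family of curves on $\tilde Z$. We have
$$(Q-\tau'b_0)\cdot\Sigma=(K_{\tilde Z}+\Theta-\tau'b_0+M)\cdot\Sigma<0 .$$
The coefficient of $b_0$ in $\Theta-\tau'b_0$ is at least $1/4$. It follows that
$$b_0\cdot\Sigma\le4C_0,\qquad Q\cdot\Sigma\le2C_0,\qquad Q_t\cdot\Sigma\le\epsilon+O(t).\tag{6.2.3}$$

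*Step 3: divisors on the fibre.* Put $m=s/\Lambda$, where $\Lambda\ge C_1/\epsilon$ is an integer. Let $b$ be a prime divisor on $Z'$ which dominates $Z_1$, so that $b\cdot\Sigma\ge1$. We claim that some $m$-light divisor lies over $b$.

This is clear if $b$ is covered or if $b=b_0$. Otherwise let $E$ compute $\delta_s(b)$, and put $\beta=a(E)/\mu(E)$ and $\lambda=\ell(E)/\mu(E)$. By (6.2.3),
$$\beta+s\lambda=\delta_s(b)\le\epsilon+2C_0\le C_1 .$$
By (6.2.2), $\operatorname{ord}_bg_t\ge-s'\lambda-O(t)$. So the coefficient of $b$ in $Q_t$ is at least
$$-s'\lambda+(\beta+s\lambda-\epsilon)-O(t)\ \ge\ \beta-2\epsilon-O(t).$$
Comparing with (6.2.3) gives $\beta\le3\epsilon$. Therefore
$$\delta_m(b)\le\beta+m\lambda\le4\epsilon<\gamma(\eta).$$
By (5.3), some divisor over $b$ has $a+m\ell<\eta$. Such a divisor is $m$-light, which proves the claim.

An element of $\mathcal O_m$ lies in $K$, and by the claim it has no poles on the generic fibre of $Z'\to Z_1$. Hence $K_m\subset\mathbb C(Z_1)\subsetneq K$. ∎

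*Proof of (6.1).* Let $\ell_j$ be the least value of $\ell$ on the divisors with $a=0$ which are vertical over $F_j$, and put $\ell_j=\infty$ if there are none. We show, by descending induction on $j$, that $m_{j-1}\ell_j\ge\rho_j$ for a rational constant $\rho_j>0$. We may assume that $\ell_j$ is finite.

Put $\rho=\epsilon_1$ if $j=k$, and $\rho=\min\{\epsilon_1,\rho_{j+1}\}$ otherwise. Let $s=\rho/\ell_j$. If $j<k$ then $\ell_j\ge\ell_{j+1}$, so $s\le m_j$. Thus $F_j$ is $s$-good.

Every divisor vertical over $F_j$ has $a+s\ell\ge\rho$. So $\delta_s\ge\gamma(\rho)$ by (5.3). Now (6.2) gives $K_{s/\Lambda}\subsetneq F_j$, that is, $s/\Lambda\le m_{j-1}$. We may take $\rho_j=\rho/\Lambda$.

Consequently every divisor vertical over $F_j$ has $a+m_{j-1}\ell\ge\min\{\rho_j,1/N\}$. Apply (5.3) once more. ∎

## §7 Constructing functions

For $n_j<i\le n_{j+1}$ put $w_i=m_j$.

**7.1 Proposition.** *There are a constant $C$ and functions $y_i\in H^0(Cw_iL)$, for $1\le i\le n$, such that $y_1,\dots,y_{n_j}$ is a transcendence basis of $F_j$ for every $j$.*

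*Proof.* Put $m=m_j$, and let $m'$ be slightly larger than $m$. Suppose that $y_1,\dots,y_{n_j}$ have been found and lie in $\mathcal O_m$. We construct the next functions in $\mathcal O_{m'}$.

*Step 1: a bounded variety.* Let $X'\to Z=\operatorname{Spec}\mathcal O_m$ be as in (4.3). Let $D$ be the sum of the divisors on $X'$ with $m\ell=\eta$. Run a $D$-MMP over $Z$, and keep the same notation for the result. We obtain contractions $X'\xrightarrow{f}Z'\to Z$ with $D=f^*\bar D$, where $\bar D$ is effective and ample over $Z$. The ring of regular functions on $X'\setminus D$ is $\mathcal O_{m'}$, so $\mathbb C(Z')=F_{j+1}$.

Write $\delta=\delta_m$ for the field $F_{j+1}$. By (6.1), $\delta\ge\gamma_0$. Every prime divisor $b$ on $Z'$ is dominated by a divisor $P$ on $X'$, which is $m$-light. So $\delta(b)\le1$. If $b$ is a component of $\bar D$, then its coefficient is $1/\mu(P)$, and
$$\gamma_0\le\delta(b)\le\frac{a(P)+\eta}{\mu(P)}\le\frac{1-1/(2N)}{\mu(P)} .$$
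Thus a bounded multiple of $\bar D$ is integral, and
$$\bar D\le2N\sum_b(1-\delta(b))\,b.\tag{7.1.1}$$

Let $W$ be a small $\mathbb Q$-factorialisation of a general fibre of $Z'\to Z$, and let $\bar D_W$ be the pullback of $\bar D$. It is nef and big. Restrict the formula of (4.5) to a resolution $\tilde W$ of $W$.

For small $t>0$, subtract the pullback of $t\bar D_W$ from the boundary and add it to $M$. The new nef part is nef and big, so it is $\mathbb Q$-linearly equivalent to an effective divisor with arbitrarily mild singularities. Pushing forward to $W$, we obtain an effective big boundary $\Delta_W$ with $K_W+\Delta_W\sim_{\mathbb Q}0$, whose log discrepancies lie between $\delta/2$ and $2\delta$.

By (3.6.1), $W$ is bounded. By (7.1.1), $-2NK_W-\bar D_W$ is pseudo-effective. So (3.6.2) shows that the order of $\bar D_W$ along any divisor over $W$ is at most a constant times $\delta$. By (3.6.3), there is a bounded integer $p$ such that $p\bar D_W$ is integral and defines a birational map.

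By the definition of $\delta$, there is then a bounded integer $q$ such that
$$p\operatorname{ord}_ED\le q\big(a(E)+m\ell(E)\big)\tag{7.1.2}$$
for every divisor $E$ over $X$ which is horizontal over $F_j$.

*Step 2: extension.* Let $V\to X$ be a log resolution of $(X,B)$ which dominates a compactification of $X'$, and on which $y=(1:y_1:\dots:y_{n_j})$ is a morphism to $\mathbb P^{n_j}$. Let $E$ run over the exceptional divisors on $V$ and the components of the strict transform of $B$. Put
$$p_E=\begin{cases}0&\text{if $E$ is $m'$-light,}\\ \lfloor q(a(E)+m\ell(E))\rfloor&\text{otherwise,}\end{cases}$$
and
$$P=\sum p_EE,\qquad\Delta=\sum\Big(1-a(E)-m\ell(E)+\frac{p_E}q\Big)E+mG .$$
The pair $(V,\Delta)$ is log smooth with coefficients in $[0,1]$, and $P\sim_{\mathbb Q}q(K_V+\Delta)$.

A general fibre of $y$ is a disjoint union of general fibres of $V$ over $Z$. Let $F$ be one of these, mapping onto the corresponding fibre of $Z'\to Z$. Let $g\in H^0(W,p\bar D_W)$. The $m'$-light divisors are divisors on $X'$ outside $D$, so they do not occur in the pullback of $D$. Together with (7.1.2), this shows that $g\in H^0(F,P|_F)$.

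Extend $g$ by zero to the other components of the fibre. By (3.8) and generic base change, $g$ is the restriction of some
$$\tilde g\in H^0\big(V,\ P+q(n_j+1)\,y^*H_\infty\big),$$
where $H_\infty$ is the hyperplane at infinity. If $j=0$ there is nothing to extend.

The divisor $y^*H_\infty$ is the common polar divisor of $y_1,\dots,y_{n_j}$. By induction it is at most a constant times the pullback of $mL$, and it contains no $m'$-light divisor. Hence $\tilde g\in\mathcal O_{m'}$.

A divisor $E$ on $X$ with $p_E\ne0$ has $a(E)\le1\le m\ell(E)/\eta$. So the pushforward of $P$ to $X$ is at most $q(1+1/\eta)mL$. Therefore $\tilde g\in H^0(CmL)$ for a constant $C$.

The functions $g$ generate $\mathbb C(W)$, and $\dim W=n_{j+1}-n_j$. So suitable extensions $\tilde g$ complete $y_1,\dots,y_{n_j}$ to a transcendence basis of $F_{j+1}$. There are at most $n$ steps, so the constants stay bounded. ∎

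## §8 A zero estimate

Let $x\in X$ be a general point. The functions $y_i-y_i(x)$ are local coordinates at $x$. Let $u$ be the monomial valuation which gives them the weights $w_i$.

**8.1 Proposition.** *Every effective divisor $\Gamma\sim_{\mathbb Q}L$ satisfies $u(\Gamma)\le nc$.*

*Proof.* Choose smooth models $Z_j$ of the fields $F_j$, small enough that the maps $Z_j\to Z_{j-1}$ are smooth morphisms and that some log resolution of $(X,B)$ is projective and log smooth over $Z_j$. Then $\delta_0(b)$ is the log discrepancy of $b$ on $Z_j$, whenever $b$ has a centre on $Z_j$.

Call a divisor $E$ over $X$ **$j$-admissible** if the restriction of $\operatorname{ord}_E$ to $F_j$ is trivial or has a centre on $Z_j$. For such an $E$ and for $i\le j$, let $A_i(E)$ be the log discrepancy on $Z_i$ of the restriction to $F_i$. It is zero if the restriction is trivial. Then $0=A_0\le A_1\le\dots\le A_j\le a$. Put
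$$\Phi_j=\sum_{i=1}^j\frac{A_i-A_{i-1}}{m_{i-1}} .$$
We prove by induction on $j<k$ that every $j$-admissible $E$ satisfies
$$\operatorname{ord}_E\Gamma\le c\Big(\ell(E)+\Phi_j(E)+\frac{a(E)-A_j(E)}{m_j}\Big).\tag{$*_j$}$$

If $a(E)=A_j(E)$, this is already known. For $j=0$ it is (3.1.3), and for $j>0$ it is the same inequality as $(*_{j-1})$.

In general, fix a divisor $b$ with a centre on $Z_j$, and consider the relevant divisors in the sense of §5. For $j=0$ all divisors are horizontal, and $b$ is omitted here and in §5. Let $t$ be the largest number such that
$$t\operatorname{ord}_E\Gamma\le m_j\big(\ell(E)+\Phi_j(E)\big)+a(E)-A_j(E)\tag{8.1.1}$$
for all relevant $E$. We must show that $t\ge m_j/c$, so we may assume that $t<m_j$.

On relevant divisors, $A_j-m_j\Phi_j$ equals $\kappa\mu$ for a rational number $\kappa$. So $t$ is a log canonical threshold, and equality holds in (8.1.1) for some $E$ with $\operatorname{ord}_E\Gamma>0$.

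The field $F_j$ is $m_j$-good. Apply (5.2) with this $\kappa$ and with the divisor $t\Gamma+(m_j-t)G$. By Bertini's theorem, adding the multiple of $G$ preserves both (8.1.1) and the equality at $E$. We conclude that $a(E)=A_j(E)$. So $(*_j)$ holds for $E$, and
$$t\operatorname{ord}_E\Gamma=m_j\big(\ell(E)+\Phi_j(E)\big)\ge\frac{m_j}c\operatorname{ord}_E\Gamma .$$
Thus $t\ge m_j/c$, which proves $(*_j)$.

Finally, $u$ is a rational multiple of a divisorial valuation, and it is $(k-1)$-admissible. We have $\ell(u)=0$, $A_j(u)=\sum_{i\le n_j}w_i$ and $a(u)=\sum_iw_i$. So the right hand side of $(*_{k-1})$ equals $nc$. ∎

*Proof of (3.2).* By (8.1), a nonzero element of $H^0(sL)$ has $u$-order at most $ncs$. It is therefore determined by its Taylor coefficients of weight at most $ncs$, and
$$h^0(sL)\le\prod_i(1+ncs/w_i).$$
On the other hand, by (7.1), $H^0(sL)$ contains the linearly independent monomials $\prod y_i^{e_i}$ with $0\le e_i\le s/(nCw_i)$. Hence $h^0(sL)\asymp\prod(1+s/w_i)$.

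By (7.1), $d_i\le Cw_i$. An element of $H^0(sL)$ has no pole along an $s$-light divisor, because $\eta<1$. So $H^0(sL)\subset K_s$, which gives $d_i\ge w_i$. This proves the estimate for $h^0(sL)$.

If $g\in H^0(sL)$ is not constant, then for a general constant $\lambda$ the function $g-\lambda$ vanishes along a divisor outside $\operatorname{Supp}L$. By (3.1.3), $1\le cs$. Thus $d_1\ge1/c$.

Suppose finally that $d_{i+1}>Cd_i$. Then $w_{i+1}>d_i\ge w_i$. So $i=n_j$ for some $j$, and $H^0(d_iL)$ is contained in $F_j$ and contains a transcendence basis of it. The contraction of (4.3), for $m=m_j$, has the required properties. ∎

## §9 Cones

*Proof of (1.3).* By (3.5) there is a log canonical boundary $B$ on $X$ with $N(K_X+B)\sim0$. Put $L=B$. Then $a+\ell$ is the log discrepancy function of $X$, so $(X,B,L)$ is an $(N,c)$-triple for any $c\ge\max\{1,1/\alpha\}$.

If $N$ divides $r$, then $-rK_X\sim rL$. Hence $d_i\le Nr_i$ and $r_i\le d_i+N$. As $d_i\ge1/c$, we get $r_i\asymp d_i$. Now apply (3.2). ∎

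*Proof of (3.3).* The case $n=1$ is trivial. We may assume that $\alpha$ is rational and that the integers $k$ with $R_k\ne0$ have no common factor. Let $\omega$ be a homogeneous generator of $\omega_Y$, of integer weight $A\ge1$. Thus elements of $R_k$ have degree $k/A$.

The punctured cone is a Seifert bundle over $U=\operatorname{Proj}R$, and $U$ with its orbifold boundary is a klt log Fano pair with standard coefficients; see [Ko]. Pulling back the complement of (3.5), we obtain a homogeneous element $h\in R$ of degree $N$ such that $(Y,\frac1N\operatorname{div}h)$ is log canonical. In particular $\alpha\le d_1(R)\le N$.

Let $X=\operatorname{Proj}R[z]$, where $z$ has weight one, and let $H$ be the divisor $z=0$. Then $X\setminus H=Y$, $H^0(sAH)=R_{\le s}$ and $\operatorname{div}_X\omega=-(A+1)H$. Let $B'$ be the closure of $\frac1N\operatorname{div}_Yh$, and put
$$B=H+B',\qquad L=AH+B'\sim_{\mathbb Q}2AH .$$
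The divisor of $\omega^{\otimes N}/h$ is $-NB$. So $N(K_X+B)\sim0$.

Suppose that $f\in R$ has top homogeneous part $f_0$, and that $(Y,t\operatorname{div}f_0)$ is log canonical. Let $D_f$ be the closure of $\operatorname{div}_Yf$ in $X$. Apply inversion of adjunction [K] along $z=0$ in $\operatorname{Spec}R[z]$ to the homogenisation of $f$, and use the contracting $\mathbb G_m$-action. This shows that $(X,H+tD_f)$ is log canonical.

Taking $f=h$, we see that $(X,B)$ is log canonical. For arbitrary $f$ we obtain
$$\operatorname{ord}_ED_f\le\frac{\deg f}{\alpha}\big(a(E)+\operatorname{ord}_EB'\big).$$
Every effective $\Gamma\sim_{\mathbb Q}L$ has the form $\frac1r\big(D_f+(2r-\deg f)AH\big)$, with $f\in R_{\le2r}$. Hence
$$\operatorname{ord}_E\Gamma\le\frac2\alpha\big(a(E)+\ell(E)\big),$$
and $(X,B,L)$ is an $(N,2/\alpha)$-triple.

We have
$$R_{\le s}\subset H^0(sL),\qquad h^{\lceil s/N\rceil}H^0(sL)\subset R_{\le2s+N}.$$
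Since $h\in R_{\le N}$, this gives $d_i\le d_i(R)\le2d_i+N$. So $d_i(R)\asymp d_i$. The upper bound for $\dim R_{\le s}$ now follows from (3.2). The lower bound follows by counting monomials in algebraically independent homogeneous elements of degrees $d_i(R)$. ∎

**9.1 The minimising valuation.** We use the following known facts. Let $x\in X$ be a klt singularity of dimension $n$.

1. The normalised volume has a minimiser $v$ [Bl]. It is quasi-monomial [X] and unique up to scaling [XZ1]. We scale it so that $A_X(v)=1$.
2. The ring $R=\operatorname{gr}_v\mathcal O_{X,x}$ is finitely generated [XZ2]. Its spectrum $Y$ is klt and carries a torus action. The grading defines the minimiser at the vertex of $Y$, again with log discrepancy one. Moreover, $R$ is also the graded ring of a Kollár component over $x$ [LX].
3. There is $\alpha_n>0$, depending only on $n$, such that $\alpha_n/v(f)\le\operatorname{lct}_x(f)\le1/v(f)$ for every nonzero $f\in\mathfrak m_x$ [Z].
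4. Under a finite quasi-étale cover of germs, the local volume is multiplied by the degree [XZ1].

*Proof of (1.1).* Let $R$ and $Y$ be as in (9.1.2). We first check that $Y$ is Gorenstein. The extended Rees algebra of the Kollár component defines a klt variety in which $Y$ is a principal prime divisor with complement $X\times\mathbb G_m$. We may assume that $K_X$ is trivial, and then so is the canonical class of this variety. Being Cohen–Macaulay, it is Gorenstein, and hence so is $Y$.

Choose a rational Reeb vector close to the one defining the grading of $R$, again of log discrepancy one. We may assume that the two degrees of any weight vector differ by a factor of at most two.

By (9.1.3), applied to $Y$, a weight vector of new degree $d$ has threshold at least $\alpha_n/(2d)$. Any element which is homogeneous of new degree $d$ degenerates under the torus to such a weight vector. By semicontinuity, it satisfies the same bound. So (3.3) applies to the new grading.

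Returning to the grading by $v$, let $d_1\le\dots\le d_n$ be its successive minima. We obtain
$$\dim\mathcal O_{X,x}/\{f\mid v(f)>s\}=\dim R_{\le s}\asymp\prod_i(1+s/d_i).$$

Choose algebraically independent homogeneous elements of $R$ of degrees $d_1,\dots,d_n$, and lift them to $f_1,\dots,f_n\in\mathfrak m_x$. By (9.1.3),
$$\alpha_n/d_i\le c_i\le1/d_i .$$
This proves the estimate for the Hilbert function. Letting $s\to\infty$ gives
$$\widehat{\operatorname{vol}}(x,X)=\operatorname{vol}(v)\le C\,c_1\cdots c_n .$$
Finally, $R$ contains a polynomial ring with generators of degrees $d_i$. Hence $\operatorname{vol}(v)\ge1/(d_1\cdots d_n)\ge c_1\cdots c_n$. ∎

*Proof of (1.2).* The index one cover is Gorenstein and canonical, and by (9.1.4) its local volume is $r\cdot\widehat{\operatorname{vol}}(x,X)$. Its minimiser is unique, so it is invariant under the Galois group. In the proof of (1.1) we may therefore choose the $f_i$ to be eigenfunctions.

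The divisor of an eigenfunction is the pullback of an effective Weil divisor on $X$ which is linearly equivalent, near $x$, to a multiple of $K_X$. The cover is étale in codimension one, so the thresholds agree. ∎
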